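\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\proc}[1]{\medbreak\noindent\textit{#1}\ }
\newcommand{\ep}{\hfill$\square$}
\newcommand{\E}{\mathbb{E}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{Characteristic factors for the density finite sums theorem\\ in nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, for every $k$, a set of positive upper Banach density in an infinite finitely generated virtually nilpotent group contains a shift of all ordered products of at most $k$ terms of some infinite sequence. This extends the density finite sums theorem of Kra, Moreira, Richter and Robertson to these groups, where the case of two terms was known. The main step is to show that the factor generated by polynomial correlation functions is characteristic for the return times averages which govern the problem.
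\end{abstract}

\section{Introduction}

One of the central advances in ergodic Ramsey theory in the 2020s was the proof of the density finite sums theorem by B. Kra, J. Moreira, F. Richter and D. Robertson \cite{KMRR4}. It grew out of their work on questions of P. Erd\H{o}s about infinite sumsets \cite{MRR,KMRR1,KMRR2}, and it is a density counterpart of Hindman's theorem.

\begin{theo}[Density Finite Sums Theorem]\label{DFS}
Let $A\subset\N$ have positive upper Banach density and let $k$ be a positive integer. Then there exist $t\geq 0$ and an infinite set $B\subset\N$ such that
$$t+\sum_{b\in F}b\in A$$
for every nonempty $F\subset B$ with at most $k$ elements.
\end{theo}

The odd numbers show that the shift $t$ is needed, and an example of E. Straus (see \cite{KMRR3}) shows that the bound on the number of terms is needed. The proof in \cite{KMRR4} builds $B$ one element at a time. It relies on the nilfactors of B. Host and B. Kra \cite{HK} to show that a next element always exists.

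The survey \cite{KMRR3} asks which amenable groups admit theorems of this kind. Density in such a group is measured as follows.

\proc{Definition:}
For a countable group $G$ and $f\in\ell^\infty(G)$ put $L_yf(x)=f(yx)$. A \textbf{left-invariant mean} is a positive linear functional $m$ on $\ell^\infty(G)$ with $m(1)=1$ and $m(L_yf)=m(f)$ for all $y$ and $f$. A set $A\subset G$ has \textbf{positive upper Banach density} if $m(1_A)>0$ for some such $m$. Equivalently, $A$ has positive upper density along some left F\o lner sequence.
\medbreak

E. Ackelsberg \cite{Ack} showed that some hypothesis is required even in abelian groups. E. Ackelsberg, A. Jamneshan and O. Shalom \cite{AJS} have recently carried Theorem \ref{DFS} over to the general abelian setting by studying systems of finite order. For nonabelian groups the closest result is due to D. Charamaras and A. Mountakis \cite{CM}. We quote it for the groups which concern us.

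\begin{theo}\label{CMthm}
Let $G$ be an infinite finitely generated virtually nilpotent group and let $A\subset G$ have positive upper Banach density. Then there exist $t\in G$ and a sequence $(b_n)$ of distinct elements such that $tb_ib_j\in A$ whenever $i<j$.
\end{theo}

The Kronecker factor is sufficient for Theorem \ref{CMthm}. For products of three or more terms the problem has, to our knowledge, remained open even in the Heisenberg group. It cannot be solved by passing to an abelian subgroup (see the remarks at the end). This paper solves it for any number of terms.

The existence of a next element depends on a family of return times averages. Regard $m$ as an invariant measure on the Stone--\v{C}ech compactification $X$ of $G$, and write $m_s$ for the mean taken in the variable $s\in G$. The averages are
\begin{equation}\label{RTT}
m_s\left[f_0(s)\int F(x_1,\ldots,x_k)\,f_1(sx_1)\cdots f_k(sx_k)\,d\sigma\right],
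\end{equation}
where $\sigma$ is a measure on $X^k$ modelled on the progressions $(b,b^2,\ldots,b^k)$. As in the return times theorem, the orbit which carries $f_0$ is fixed before the other orbits are chosen. Here it is the orbit of the identity, so it cannot be assumed to be typical.

\proc{Definition:}
A factor of $(X,m)$ is \textbf{characteristic for the averages} (\ref{RTT}) if these averages vanish for all $F\in L^2(\sigma)$ whenever one of $f_0,\ldots,f_k$ has conditional expectation zero on the factor.
\medbreak

The idea of looking beyond the nilfactors for such a factor comes from I. Assani and K. Presser \cite{AP}. For the multiterm return times averages they showed that factors larger than the nilfactors give upper bounds which do not depend on the other systems, and they derived the characteristic property from a convergence theorem which was already available. Our argument resembles theirs in these respects, with different ingredients. Our factor $\W$ is generated by all polynomial correlation functions of nilpotent actions. Our convergence theorem is that of M. Walsh \cite{Walsh}, in the form given by P. Zorin-Kranich \cite{ZK}. The factor $\W$, the measure $\sigma$ and the coordinate groups in our first result are defined in Section 2.

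\begin{theo}\label{Char}
Let $m$ be an ergodic left-invariant mean on a coordinate group. The factor $\W$ is characteristic for the averages (\ref{RTT}). Moreover, the $L^1$ norm of the conditional expectation of any one $f_i$ on $\W$ gives an upper bound for these averages which is uniform in the other functions.
\end{theo}

Combining Theorem \ref{Char} with the nilpotent multiple recurrence theorem of A. Leibman \cite{Leib}, we obtain our main result.

\begin{theo}\label{Main}
Let $G$ be an infinite finitely generated virtually nilpotent group, or a nontrivial unipotent group over a countable field of characteristic zero. Let $A\subset G$ have positive upper Banach density and let $k$ be a positive integer. Then there exist $t\in A$ and a sequence $(b_n)$ of distinct elements of $G$ such that
$$t\,b_{i_1}b_{i_2}\cdots b_{i_r}\in A\qquad\text{whenever } 1\leq r\leq k \text{ and } i_1<i_2<\cdots<i_r.$$
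\end{theo}

From \cite{KMRR4} we take the idea of a measure on progressions, the inductive construction of the sequence, and the use of multiple recurrence in the inductive step. That correlation sequences can stand in for nilsequences goes back to N. Frantzikinakis \cite{Fra}. What is new is that we never determine the structure of $\W$. Only the convergence of its averages is used, and this is why the argument extends to nonabelian groups.

\section{The correlation factor $\W$ is characteristic for the return times averages along progressions}

Let $R$ be either $\Z$ or a countable field of characteristic zero. We work with nilpotent groups written in exponential coordinates over $R$.

\proc{Definition:}
Let $D\geq1$, and give the $i$-th coordinate of $R^D$ a positive integer weight $w_i$. A \textbf{coordinate group} is the set $G=R^D$ with a group law $xy=x+y+B(x,y)$ such that
\begin{itemize}
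\item each $B_i$ is a polynomial over $R$ whose monomials involve both $x$ and $y$ and have weighted degree at most $w_i$;
\item $x^n=nx$ for all $x\in G$ and $n\in\Z$.
\end{itemize}
\medbreak

For a nonzero integer $q$, the set $G_q=qR^D$ of $q$-th powers is a normal subgroup of finite index, and its cosets are the congruence classes modulo $q$. In the coordinates $x/q$ it is again a coordinate group. So is $G^2=G\times G$.

Let $H$ be the group of all maps $h:G\to G$ of the form $h(x)_i=x_i+p_i(x)$, where $p_i$ is a polynomial over $R$ of weighted degree less than $w_i$. For $h\in H$ and any polynomial $Q$, the difference $Q\circ h-Q$ has smaller weighted degree than $Q$. List the monomials of weighted degree at most $\max_i w_i$, in order of decreasing degree, as a vector $v(x)$. Then $v(h(x))=\rho(h)v(x)$ defines an embedding $\rho$ of $H$ into a group $UT_N(R)$ of upper unitriangular matrices. The entries of $\rho(h)$ are polynomials in the coefficients of $h$. In particular $H$ is countable and nilpotent.

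The group $H$ contains the left and right translations of $G$. For $j\neq0$ and $y\in G_j$ it also contains the map $\tau_j(y)$ determined by
\begin{equation}\label{root}
(\tau_j(y)b)^j=y\,b^j .
\end{equation}
Indeed $\tau_j(jz)b=z+b+j^{-1}B(jz,jb)$, and the coefficients of this map are polynomials in $z$ over $R$. By (\ref{root}), $\tau_j:G_j\to H$ is an injective homomorphism. Since $H$ is amenable, we can fix an $H$-invariant mean $M$ on $\ell^\infty(G)$. It is both left and right invariant.

\proc{Definition:}
\begin{itemize}
\item A function $C$ on $R^n$ is \textbf{elementary} if
$$C(x)=\int_\Omega f_1(P_1(x)\omega)\cdots f_\ell(P_\ell(x)\omega)\,d\mu(\omega).$$
Here a subgroup $K$ of some $UT_N(R)$ acts on the probability space $(\Omega,\mu)$ by measure preserving transformations, the $f_\alpha$ are bounded, and the matrix entries of each $P_\alpha:R^n\to K$ are polynomials over $R$.
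\item A function $C$ is a \textbf{correlation function} if there is $q\geq1$ such that $x\mapsto C(x_0+qx)$ is elementary for every $x_0\in R^n$.
\item $\W(R^n)$ is the uniform closure of the set of correlation functions, and $\W=\W(G)$.
\end{itemize}
\medbreak

Taking products and disjoint unions of probability spaces shows that the elementary functions form an algebra closed under conjugation. Hence $\W(R^n)$ is a unital $C^*$-algebra. A polynomial map $\theta$ over $R$ satisfies $\theta(x_0+qx)=\theta(x_0)+q\theta'(x)$ with $\theta'$ polynomial over $R$. Hence these algebras are stable under polynomial substitutions.

We now state the convergence theorem on which the section rests. A difference of a map $P:\Gamma\to K$ between groups is a map $x\mapsto P(x)^{-1}P(gxg')$ with $g,g'\in\Gamma$. The map $P$ is called polynomial if there is a decreasing chain of subgroups $K=K_0\supset K_1\supset\cdots$, eventually trivial and with $[K_n,K_{n'}]\subset K_{n+n'}$, such that all $n$-fold differences of $P$ take values in $K_n$. We write $\E_{h\in F}$ for the average over a finite set $F$.

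\begin{theo}[{\cite{Walsh}, \cite[Theorem 1.1]{ZK}}]\label{WZK}
Let $\Gamma$ be a countable amenable group, let a nilpotent group $K$ act on a probability space by measure preserving transformations, and let $P_1,\ldots,P_\ell:\Gamma\to K$ be polynomial. For bounded $f_1,\ldots,f_\ell$ and any left F\o lner sequence $(F_N)$ in $\Gamma$, the averages
$$\E_{x\in F_N}\prod_{\alpha=1}^\ell f_\alpha\circ P_\alpha(x)$$
converge in $L^2$, and the limit does not depend on the F\o lner sequence.
\end{theo}

The first lemma collects the consequences of this theorem which we need.

\begin{lemma}\label{means}
Let $G$ be a coordinate group.
\begin{enumerate}
\item[(i)] For $C\in\W$ and any left F\o lner sequence $(F_N)$,
$$\lim_N\sup_{y\in G}\left|\E_{h\in F_N}C(hy)-M(C)\right|=0.$$
All left-invariant means agree with $M$ on $\W$.
\item[(ii)] For $C\in\W(G^2)$ and left-invariant means $m',m''$ on $G$, both $m'_xm''_yC(x,y)$ and $m''_ym'_xC(x,y)$ equal the limit of the averages of $C$ along any left F\o lner sequence in $G^2$.
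\item[(iii)] If $C\in\W$ is nonnegative and $j\neq0$, then $M_b\,C(b^j)\leq[G:G_j]\,M(C)$.
\end{enumerate}
\end{lemma}

\proc{Proof:}
We first check that a map $P:G\to K\leq UT_N(R)$ with polynomial entries is polynomial in the sense of Theorem \ref{WZK}. Let $d$ bound the weighted degrees of the entries, with $d\geq 1$. Say that a map has level $n$ if, for all $i<j$, its $(i,j)$ entry has weighted degree at most $d(j-i)-n$, the entry being zero when this number is negative. Then $P$ has level $0$, and the inverse of a map of level $0$ has level $0$. The map $x\mapsto gxg'$ belongs to $H$, so the identity
$$P(x)^{-1}P(gxg')=1+P(x)^{-1}\big(P(gxg')-P(x)\big)$$
shows that taking a difference raises the level by one. A map of level $n$ takes values in the group $K_n$ of matrices in $K$ whose $(i,j)$ entry vanishes when $0<d(j-i)<n$. These groups form a chain of the required kind.

Thus the averages of an elementary function have the same limit along all left F\o lner sequences. Let $C$ be a correlation function with modulus $q$, and fix $x_0\in G$. The function $y\mapsto C(yx_0)$ is elementary on the coordinate group $G_q$. The sets $\{y\in G_q:yx_0\in F_N\}$ form a left F\o lner sequence in $G_q$, of size $([G:G_q]^{-1}+o(1))|F_N|$. Summing over the cosets, we see that the averages of $C$ also have a common limit. This passes to uniform limits. Since $(F_Ny_N)$ is a left F\o lner sequence for any choice of $y_N$, the convergence in (i) is uniform in $y$. Applying a left-invariant mean in the variable $y$ identifies the limit with the value of that mean on $C$. This proves (i).

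Both iterated means in (ii) are left-invariant means on $G^2$, so (ii) follows from (i) for that group.

For (iii), put $M'(f)=M_bf(b^j)$. By (\ref{root}) we have $M'(L_yf)=M'(f)$ for $y\in G_j$. The average of $M'(L_cf)$ over a set of coset representatives $c$ of $G_j$, chosen to contain the identity, is therefore a left-invariant mean on $G$. It agrees with $M$ on $\W$, and (iii) follows.
\ep
\medbreak

We can now describe the factor. Fix an extreme point $m$ of the convex set of left-invariant means on $G$. Identify $\ell^\infty(G)$ with $C(X)$, where $X$ is the Stone--\v{C}ech compactification of $G$. Then $m$ is an ergodic measure for the left action of $G$ on $X$.

Let $Y$ be the compact space with $C(Y)=\W$, and let $\nu$ be the measure on $Y$ defined by $M$. By Lemma \ref{means}(i), $(Y,\nu)$ is a factor of $(X,m)$. For $f\in\ell^\infty(G)$ we write $\wt f\in L^\infty(\nu)$ for the conditional expectation of $f$ on this factor. For $y\in G$ and $C\in\W$ we have
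$$\wt{L_yf}=L_y\wt f,\qquad \wt{Cf}=C\wt f,\qquad m(Cf)=\int C\wt f\,d\nu .$$
The function $\wt f$ can be approximated in $L^1(\nu)$ by elements of $\W$ bounded by $\|f\|_\infty$, and these can be taken nonnegative if $f$ is.

Polynomial maps from $G$ to $G$ extend to continuous maps of $Y$, for which we keep the same notation. The group $H$ preserves $\nu$. By Lemma \ref{means}(iii), for $y\in G$ and $j\neq0$ the image of $\nu$ under $b\mapsto yb^j$ is at most $[G:G_j]\nu$. Hence $\phi(yb^j)$ is well defined for $\phi\in L^1(\nu)$, and
\begin{equation}\label{abscont}
\int_Y|\phi(yb^j)|\,d\nu(b)\leq[G:G_j]\,\|\phi\|_{L^1(\nu)} .
\end{equation}

\proc{Definition:}
For a finite set $J$ of nonzero integers, $\sigma_J$ is the probability measure on $X^J$ given by
$$\int\bigotimes_{j\in J}f_j\,d\sigma_J=\int_Y\prod_{j\in J}\wt f_j(b^j)\,d\nu(b).$$
We write $\sigma$ for $\sigma_{\{1,\ldots,k\}}$.
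\medbreak

The right side is multilinear and is nonnegative on indicator functions. It therefore defines a finitely additive probability on the clopen subsets of $X^J$, and hence a measure. The same remark applies to infinite products of copies of $X$.

The measure $\sigma_J$ need not be invariant under the diagonal action of $G$. The next lemma shows that diagonal translations nevertheless produce correlation functions. Its proof uses a relative form of co-induction, of the kind found in the work of T. Austin \cite{Austin}.

\begin{lemma}\label{Gram}
For any $f_j,f_j'\in\ell^\infty(G)$, $j\in J$, the function
$$(y,y')\longmapsto\int\bigotimes_{j\in J}\left(L_yf_j\cdot L_{y'}f'_j\right)d\sigma_J$$
belongs to $\W(G^2)$.
\end{lemma}

\proc{Proof:}
Let $\Omega$ be the set of points $\omega\in X^{J\times H}$ such that
$$\omega_{j,\tau_j(y)h}=y\,\omega_{j,h}\qquad\text{for all } j\in J,\ y\in G_j,\ h\in H.$$
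Choosing a representative of each coset $\tau_j(G_j)h$ identifies $\Omega$ with a product of copies of $X$. Define a probability measure $\mu$ on $\Omega$ by
$$\int\prod_{(j,h)\in S}g_{j,h}(\omega_{j,h})\,d\mu=\int_Y\prod_{(j,h)\in S}\wt g_{j,h}\big((hb)^j\big)\,d\nu(b),$$
where $S$ is any finite set of the chosen pairs $(j,h)$ and $g_{j,h}\in\ell^\infty(G)$. By (\ref{root}) and the relation $\wt{L_yg}=L_y\wt g$, the same formula holds for every other choice of representatives.

The group $H$ acts on $\Omega$ by $(h'\omega)_{j,h}=\omega_{j,hh'}$. This action preserves $\mu$, because right multiplication permutes the cosets and $H$ preserves $\nu$. The distribution of $(\omega_{j,\mathrm{id}})_{j\in J}$ is $\sigma_J$.

Let $q\geq1$ be a common multiple of the elements of $J$. Put $F_j(\omega)=f_j(\omega_{j,\mathrm{id}})$, and define $F_j'$ in the same way. For $y\in G_q$ we have $F_j(\tau_j(y)\omega)=(L_yf_j)(\omega_{j,\mathrm{id}})$. So for $y=qx$ and $y'=qx'$ the function in the lemma equals
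$$\int\prod_{j\in J}F_j(\tau_j(qx)\omega)\,F_j'(\tau_j(qx')\omega)\,d\mu(\omega),$$
which is elementary in $(x,x')$.

For a general congruence class write $y_0+qx$ as the group product of $y_0$ and $q\theta(x)$, where $\theta$ is polynomial over $R$. Then $L_{y_0+qx}f_j=L_{q\theta(x)}(L_{y_0}f_j)$, and likewise for $y'$. The previous case applies to the translated functions.
\ep
\medbreak

From now on we fix a left F\o lner sequence $(F_N)$ in $G$. The following lemma gives an upper bound for a weighted average which does not depend on the sequence being averaged. It plays the part that the uniform bounds play in \cite{AP}, and it is close in spirit to the orthogonality criterion of \cite{BFKO}. This is the only place where the ergodicity of $m$ is used.

\begin{lemma}\label{Upbound}
Let $(u_y)_{y\in G}$ be vectors of norm at most $1$ in a Hilbert space, and suppose that $(y,y')\mapsto\langle u_y,u_{y'}\rangle$ belongs to $\W(G^2)$. Then for every $f\in\ell^\infty(G)$
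$$\limsup_N\ m_y\left\|\E_{h\in F_N}f(hy)\,u_{hy}\right\|^2\leq\|\wt f\|_{L^1(\nu)}^2 .$$
\end{lemma}

\proc{Proof:}
We may assume that the $u_y$ span a dense subspace. Then for every vector $e$ the function $c_e(y)=\langle u_y,e\rangle$ belongs to $\W$. Fix $\epsilon>0$, and choose a maximal orthonormal family $e_1,\ldots,e_n$ with $M(|c_{e_i}|^2)>\epsilon$ for each $i$. Bessel's inequality gives $n\leq1/\epsilon$. Write $u_y=u_y'+u_y''$, where $u_y'$ is the projection of $u_y$ on the span of the $e_i$.

The function
$$\langle u''_y,u''_{y'}\rangle=\langle u_y,u_{y'}\rangle-\sum_{i=1}^nc_{e_i}(y)\overline{c_{e_i}(y')}$$
belongs to $\W(G^2)$. It also equals $\langle u_y,u''_{y'}\rangle$. By maximality, $M_y|\langle u''_y,u''_{y'}\rangle|^2\leq\epsilon$ for every $y'$. We expand the square of the norm, apply the Cauchy--Schwarz inequality, and use Lemma \ref{means}(i) and (ii) on $G^2$. This gives
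$$\left\|\E_{h\in F_N}f(hy)u''_{hy}\right\|^4\leq\|f\|_\infty^4\,\E_{h,h'\in F_N}\left|\langle u''_{hy},u''_{h'y}\rangle\right|^2\leq\|f\|_\infty^4\,(\epsilon+o(1)),$$
uniformly in $y$.

For the other component, the mean ergodic theorem for the ergodic measure $m$ gives
$$m_y\left\|\E_{h\in F_N}f(hy)u'_{hy}\right\|^2=\sum_{i=1}^n m_y\left|\E_{h\in F_N}(fc_{e_i})(hy)\right|^2\longrightarrow\sum_{i=1}^n|m(fc_{e_i})|^2 .$$
The last sum is the supremum of $|m(fc_e)|^2$ over the vectors $e$ of norm at most $1$ in the span of the $e_i$. Since $c_e\in\W$ and $|c_e|\leq1$, we have $|m(fc_e)|\leq\|\wt f\|_{L^1(\nu)}$. The two components are orthogonal, so letting $\epsilon$ tend to $0$ proves the lemma.
\ep
\medbreak

Lemma \ref{Upbound} controls the function which lies on the orbit of the identity. The next lemma lets us move any term of the progression to that position.

\begin{lemma}\label{Reroot}
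Let $f_0,\ldots,f_k\in\ell^\infty(G)$. For each $i\in\{0,\ldots,k\}$,
$$m_y\left[f_i(y)\int_Y\prod_{j\neq i}\wt f_j(yb^{j-i})\,d\nu(b)\right]=M_b\int_Y\prod_{j=0}^k\wt f_j(yb^j)\,d\nu(y).$$
In particular the left side does not depend on $i$.
\end{lemma}

\proc{Proof:}
Let $J_i=\{j-i:0\leq j\leq k,\ j\neq i\}$. The integral on the left equals $\int\bigotimes_{j\neq i}L_yf_j\,d\sigma_{J_i}$, where $f_j$ is placed in the coordinate $j-i$. By Lemma \ref{Gram} it belongs to $\W$ as a function of $y$. Hence the left side depends on $f_i$ only through $\wt f_i$. By (\ref{abscont}) and the invariance of $\nu$, both sides are continuous in each $\wt f_j$ for the $L^1(\nu)$ norm, as long as the functions stay bounded. We may therefore assume that all the $f_j$ belong to $\W$.

In that case Lemma \ref{means}(ii) shows that the left side is
$$M_bM_y\prod_{j=0}^kf_j(yb^{j-i}).$$
For fixed $b$ we replace $y$ by $yb^i$, using the right invariance of $M$. This gives the right side.
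\ep
\medbreak

Theorem \ref{Char} is contained in the following precise statement.

\begin{theo}\label{CharBound}
Let $f_0,\ldots,f_k\in\ell^\infty(G)$ be bounded by $1$ and let $F\in L^2(\sigma)$. Then
$$\left|m_s\left[f_0(s)\int F\cdot\bigotimes_{j=1}^kL_sf_j\,d\sigma\right]\right|\leq\|F\|_{L^2(\sigma)}\min_{0\leq i\leq k}\|\wt f_i\|_{L^1(\nu)} .$$
\end{theo}

\proc{Proof:}
For $s\in G$ define the element
$$V_N(s)=\E_{h\in F_N}f_0(hs)\bigotimes_{j=1}^kL_{hs}f_j$$
of $L^2(\sigma)$. By the left invariance of $m$, the quantity to be bounded equals $\left|m_s\int F\,V_N(s)\,d\sigma\right|$ for every $N$. It is therefore at most $\|F\|_{L^2(\sigma)}\left(m_s\|V_N(s)\|^2\right)^{1/2}$.

Put $f_j^{h,h'}=L_hf_j\cdot\overline{L_{h'}f_j}$. Since $L_{hs}=L_sL_h$, expanding the square gives
$$m_s\|V_N(s)\|^2=\E_{h,h'\in F_N}\ m_s\left[f_0^{h,h'}(s)\int\bigotimes_{j=1}^kL_sf_j^{h,h'}\,d\sigma\right].$$
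Fix $i$. By Lemma \ref{Reroot} this equals
$$\E_{h,h'\in F_N}\ m_y\left[f_i^{h,h'}(y)\int\bigotimes_{j\neq i}L_yf_j^{h,h'}\,d\sigma_{J_i}\right]=m_y\left\|\E_{h\in F_N}f_i(hy)\,u_{hy}\right\|^2,$$
where $u_y=\bigotimes_{j\neq i}L_yf_j\in L^2(\sigma_{J_i})$. By Lemma \ref{Gram} these vectors satisfy the hypothesis of Lemma \ref{Upbound}. Thus the upper limit of $m_s\|V_N(s)\|^2$ is at most $\|\wt f_i\|_{L^1(\nu)}^2$.
\ep
\medbreak

\section{Sets of positive density in nilpotent groups contain shifted finite products}

We keep the coordinate group $G$, the ergodic mean $m$ and the notation of Section 2. The construction of the sequence keeps track of $k$ sets, of which the $r$-th must receive the products of $r$ terms not yet chosen.

\proc{Definition:}
A tuple $(A_1,\ldots,A_k)$ of subsets of $G$ is \textbf{positive} if
$$\Lambda(A_1,\ldots,A_k):=\int1_{A_1}\otimes\cdots\otimes1_{A_k}\,d\sigma>0.$$
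For $s\in G$, the \textbf{$s$-refinement} of the tuple is
$$(A_1\cap s^{-1}A_2,\ \ldots,\ A_{k-1}\cap s^{-1}A_k,\ A_k).$$
\medbreak

We must find a positive tuple to start from, and then show that positivity survives a suitable refinement. Both steps use Leibman's theorem \cite{Leib}: if $T_1,\ldots,T_k$ are invertible measure preserving transformations of a probability space which generate a nilpotent group, and $\mu(E)>0$, then
$$\mu(E\cap T_1^{-n}E\cap\cdots\cap T_k^{-n}E)>0$$
for some $n\geq1$. The next lemma puts it in the form we need, by a compactness argument of the type used in \cite{BHMP}.

\begin{lemma}\label{Rec}
Let $\Phi\in L^\infty(\nu)$ satisfy $0\leq\Phi\leq1$ and $\int\Phi\,d\nu>0$. Let $a\in\W$ be nonnegative and let $q\geq1$. Suppose that for each $h\in G$ there are $T_1,\ldots,T_k\in H$ such that
$$a(h^{qn})\geq\int\Phi\cdot\prod_{r=1}^k\Phi\circ T_r^n\,d\nu\qquad\text{for all } n\geq1.$$
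Then $M(a)>0$.
\end{lemma}

\proc{Proof:}
We claim that there is an integer $L$ such that
\begin{equation}\label{unif}
\sum_{n=1}^L\int\Phi\cdot\prod_{r=1}^k\Phi\circ T_r^n\,d\nu\geq\frac1L\qquad\text{for all } T_1,\ldots,T_k\in H.
\end{equation}
Let $\Gamma$ be the free nilpotent group on generators $\gamma_1,\ldots,\gamma_k$ whose class is that of $H$. If the claim fails, then for each $L$ some tuple violates (\ref{unif}). This tuple defines an action of $\Gamma$ on $Y$. The image of $\nu$ under $b\mapsto(\Phi(\gamma b))_{\gamma\in\Gamma}$ is a shift-invariant measure on $[0,1]^\Gamma$. Let $\mu$ be a weak limit point of these measures as $L\to\infty$, and let $\xi$ be the coordinate at the identity. Then $\int\xi\,d\mu=\int\Phi\,d\nu>0$, while $\int\xi\cdot\prod_r\xi\circ\gamma_r^n\,d\mu=0$ for all $n\geq1$. This contradicts Leibman's theorem for the set $\{\xi>0\}$.

By (\ref{unif}) we have $\sum_{n=1}^La(h^{qn})\geq1/L$ for every $h\in G$. Taking the mean in $h$ and using Lemma \ref{means}(iii), we obtain
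$$\frac1L\leq\sum_{n=1}^L[G:G_{qn}]\,M(a),$$
so $M(a)>0$.
\ep
\medbreak

The following lemma chooses the shift and provides the basis of the induction.

\begin{lemma}\label{Shift}
If $m(1_A)>0$, then there is $t\in A$ such that $(t^{-1}A,\ldots,t^{-1}A)$ is positive.
\end{lemma}

\proc{Proof:}
Let $\phi=\wt{1_A}$, so that $\int\phi\,d\nu>0$. Since $L_t1_A=1_{t^{-1}A}$, Lemma \ref{Reroot} with $i=0$ gives
$$m_t\left[1_A(t)\,\Lambda(t^{-1}A,\ldots,t^{-1}A)\right]=M(a),\qquad\text{where}\quad a(h)=\int_Y\prod_{j=0}^k\phi(yh^j)\,d\nu(y).$$
The function $a$ is elementary for the action of $H$ on $(Y,\nu)$. Lemma \ref{Rec} applies with $\Phi=\phi$, $q=1$ and $T_r$ the right translation by $h^r$. Hence $M(a)>0$, and some $t\in A$ has the required property.
\ep
\medbreak

We turn to the inductive step, where the characteristic property of $\W$ enters.

\begin{lemma}\label{Step}
If $(A_1,\ldots,A_k)$ is positive, then its $s$-refinement is positive for infinitely many $s\in A_1$.
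\end{lemma}

\proc{Proof:}
Put $g_r=1_{A_r}$ and $\phi_r=\wt g_r$ for $1\leq r\leq k$, and put $g_{k+1}=1$. Let $F=g_1\otimes\cdots\otimes g_k$. The value of $\Lambda$ on the $s$-refinement is
$$\Theta(s)=\int F\cdot\bigotimes_{r=1}^kL_sg_{r+1}\,d\sigma .$$
Finite subsets of $G$ have mean zero, so it is enough to prove that $I=m_s[g_1(s)\Theta(s)]$ is positive.

Fix $\epsilon>0$ and choose $C_r\in\W$ with $0\leq C_r\leq1$ and $\|\phi_r-C_r\|_{L^1(\nu)}\leq\epsilon$. Put $C_{k+1}=1$. The constants implied by $O(\epsilon)$ below depend only on $G$ and $k$. The function $g_r-C_r$ is bounded by $1$, and its conditional expectation has $L^1$ norm at most $\epsilon$. Applying Theorem \ref{CharBound} $k$ times, with $F$ unchanged, we get
$$I=m_s\left[C_1(s)\int\bigotimes_{r=1}^k\left(g_r\cdot L_sC_{r+1}\right)d\sigma\right]+O(\epsilon).$$
Since $L_sC_{r+1}\in\W$, the definition of $\sigma$ shows that the inner integral is
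$$\int_Y\prod_{r=1}^k\phi_r(b^r)\,C_{r+1}(sb^r)\,d\nu(b).$$
By (\ref{abscont}) we may replace each $\phi_r$ by $C_r$ here, with an error $O(\epsilon)$ which is uniform in $s$. Thus
$$I=m_sM_b\prod_{r=1}^kC_r(b^r)\,C_r(sb^{r-1})+O(\epsilon).$$

The product belongs to $\W(G^2)$. By Lemma \ref{means}(ii) we may replace $m_sM_b$ by $M_bM_s$. For fixed $b$ we substitute $s=hb$, using the right invariance of $M$, and then we exchange the two means again. This yields
$$I=M_hM_b\prod_{r=1}^kC_r(b^r)\,C_r(hb^r)+O(\epsilon).$$
The inner mean belongs to $\W$ as a function of $h$, by Lemma \ref{Gram}. By (\ref{abscont}) it differs by $O(\epsilon)$, uniformly in $h$, from
$$a(h)=\int_Y\prod_{r=1}^k\phi_r(b^r)\,\phi_r(hb^r)\,d\nu(b).$$
Letting $\epsilon$ tend to $0$, we conclude that $a\in\W$ and $I=M(a)$.

Let $\Phi(b)=\prod_{r=1}^k\phi_r(b^r)$, so that $\int\Phi\,d\nu=\Lambda(A_1,\ldots,A_k)>0$. Take $q=k!$, and for $h\in G$ put $T_r=\tau_r(h^q)\in H$. Since $\tau_r$ is a homomorphism, (\ref{root}) gives $h^{qn}b^r=(T_r^nb)^r$. All the $\phi_r$ take values in $[0,1]$, so
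$$\phi_r(h^{qn}b^r)=\phi_r\big((T_r^nb)^r\big)\geq\Phi(T_r^nb)$$
for $\nu$-a.e. $b$. Therefore $a(h^{qn})\geq\int\Phi\cdot\prod_r\Phi\circ T_r^n\,d\nu$ for all $n\geq1$. Lemma \ref{Rec} shows that $I=M(a)>0$.
\ep
\medbreak

Iterating Lemma \ref{Step} produces the sequence.

\begin{lemma}\label{Seq}
If $(A_1,\ldots,A_k)$ is positive, then there is a sequence $(b_n)$ of distinct elements of $G$ such that $b_{i_1}\cdots b_{i_r}\in A_r$ whenever $1\leq r\leq k$ and $i_1<\cdots<i_r$.
\end{lemma}

\proc{Proof:}
Start with $A_r^0=A_r$. Suppose that the positive tuple $(A_r^{n-1})_r$ has been constructed. By Lemma \ref{Step} there is $b_n\in A_1^{n-1}$, different from $b_1,\ldots,b_{n-1}$, whose refinement is positive. Call this refinement $(A_r^n)_r$. Then
$$A_r^n\subset A_r^{n-1}\quad(r\leq k),\qquad b_nA_r^n\subset A_{r+1}^{n-1}\quad(r<k).$$
We show by induction on $r$ that $b_{i_1}\cdots b_{i_r}\in A_r^{i_1-1}$. For $r=1$ this is the choice of $b_{i_1}$. For $r>1$ the induction hypothesis gives
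$$b_{i_2}\cdots b_{i_r}\in A_{r-1}^{i_2-1}\subset A_{r-1}^{i_1},$$
and multiplying on the left by $b_{i_1}$ lands in $A_r^{i_1-1}$. Finally $A_r^{i_1-1}\subset A_r$.
\ep
\medbreak

It remains to reduce Theorem \ref{Main} to the case of a coordinate group.

\proc{Proof of Theorem \ref{Main}:}
Suppose first that $G$ is unipotent over a field $R$. Choose a basis of its Lie algebra adapted to the lower central series, and give each basis vector the index of the last term of the series which contains it as its weight. The Baker--Campbell--Hausdorff formula then makes $G$ a coordinate group over $R$. In this case put $G'=G$.

If $G$ is infinite, finitely generated and virtually nilpotent, it has a nontrivial torsion-free nilpotent subgroup of finite index. Choose a basis $e_1,\ldots,e_D$ as above in the rational Mal'cev Lie algebra of this subgroup. For a sufficiently divisible integer $n$, the set $G'=\exp(\sum_i\Z\,ne_i)$ is a subgroup of finite index, and the Baker--Campbell--Hausdorff formula has integer coefficients in the basis $(ne_i)$; see \cite[Chapter 6]{Segal}. Thus $G'$ is a coordinate group over $\Z$.

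Take a left-invariant mean on $G$ which is positive on $A$. It is positive on $A\cap t_0G'$ for some $t_0$, and hence on $A'=t_0^{-1}A\cap G'$. Its normalized restriction to $G'$ is a left-invariant mean on $G'$. The continuous affine function $m\mapsto m(1_{A'})$ attains its maximum over the left-invariant means on $G'$ at an extreme point $m$, and $m(1_{A'})>0$.

Apply Lemma \ref{Shift} to $A'$ and $m$ to obtain $t'\in A'$, and then apply Lemma \ref{Seq} to the tuple $(t'^{-1}A',\ldots,t'^{-1}A')$. The theorem follows with $t=t_0t'$.
\ep
\medbreak

\proc{Remarks:}
\begin{enumerate}
\item The order of the factors in Theorem \ref{Main} cannot be reversed, and the theorem does not follow from its abelian case. Let $G=\Z^3$ with the Heisenberg law $(x,y,z)(x',y',z')=(x+x',y+y',z+z'+xy')$. Put
$$E_N=\{(x,y,z):|x|,|y|\leq N,\ |z|\leq N^2\},\qquad g_N=(2^N,4^N,0),\qquad A=\bigcup_NE_Ng_N.$$
The sets $E_Ng_N$ form a left F\o lner sequence, so $A$ has positive upper Banach density.
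\begin{itemize}
\item A coset of an abelian subgroup projects into a line in the $(x,y)$ plane. It therefore meets $A$ in a finite set.
\item Suppose that the $b_n$ are distinct and $tb_jb_i\in A$ whenever $i<j$. Fix $i,i'$ and let $c=b_i^{-1}b_{i'}$. For large $j$ the points $tb_jb_i$ and $tb_jb_{i'}$ lie in the same block $E_Ng_N$, with $N\to\infty$ as $j\to\infty$. Then $g_Ncg_N^{-1}\in E_N^{-1}E_N$, so $c_3+2^Nc_2-4^Nc_1=O(N^2)$. This forces $c$ to be central. All the products $tb_jb_i$ then lie in one coset of the center, which contradicts the previous point.
\end{itemize}
\item For $G=\Z$ and $A\subset\N$, an ergodic mean which is positive on $A$ gives $\N$ full measure. The admissible $s$ in Lemma \ref{Step} form a set of positive measure, so they can be taken in $\N$. We thus recover Theorem \ref{DFS}, with $t\in A$, by a proof which does not use the structure theorem of \cite{HK}.
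\item We do not know whether all orders of the factors can be obtained at once when $A$ has positive density along a two-sided F\o lner sequence. The proof of Lemma \ref{Upbound} needs ergodicity under left translations alone, which an extreme two-sided invariant mean need not have.
\end{enumerate}

\end{document}
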